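\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\bar}{\overline}
\renewcommand{\phi}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\XX}{{\mathfrak X}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{Tr}}

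\title[The Weil-Petersson metric and moduli of solitons]
{The Weil-Petersson Metric and the Quasi-Projectivity of the Moduli Space
of Fano K\"ahler-Ricci Solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Weil-Petersson type metric of Cao, Sun and Zhang defines a
K\"ahler metric with continuous potentials on the entire moduli space of Fano
K\"ahler-Ricci solitons, with no assumption on automorphisms or on small
deformations. We then compactify the moduli space, extend the metric, and bound
it from below up to the boundary. It follows that the compactification is
projective, and that the moduli space is quasi-projective and has finite
Weil-Petersson volume.
\end{abstract}

\maketitle

\section{Introduction}

When the members of a family of complex manifolds carry canonical metrics, the
$L^2$ norm of infinitesimal deformations gives a metric on the parameter space.
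For Riemann surfaces this is the classical Weil-Petersson metric. Ahlfors
\cite{ahl} proved that it is K\"ahler, and Wolpert \cite{wol} used its extension
to the Deligne-Mumford compactification to embed that space projectively.

In higher dimensions, the K\"ahler property is due to Koiso \cite{koi} for
K\"ahler-Einstein manifolds. For metrics of constant scalar curvature, Fujiki and
Schumacher \cite{fs} wrote the Weil-Petersson form as a fiber integral, and
Dervan and Naumann \cite{dn} treated moduli spaces along which the automorphism
group jumps. The moduli space of Fano K\"ahler-Einstein manifolds was
compactified by Odaka \cite{od} and Li-Wang-Xu \cite{lwx1}. In \cite{lwx2}, Li,
Wang and Xu extended the Weil-Petersson current to the compactification with
continuous potentials. They deduced that the CM line bundle is nef and big and
that the moduli space is quasi-projective. Projectivity of the compactification
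was proved later, by algebraic methods, by Xu and Zhuang \cite{xz}.

Less is known for Fano K\"ahler-Ricci solitons. Inoue \cite{ino} constructed
their moduli space $\M$ as a Hausdorff complex analytic space. He pointed out
that the irrationality of the modified Futaki invariant leaves no candidate for a
CM line bundle. Cao, Sun and Zhang \cite{csz}, building on \cite{csyz}, defined
a Weil-Petersson type metric for families of solitons. They proved that it is
K\"ahler on the Kuranishi space of $M$ if $\Aut_0(M)$ acts trivially on that space
and all small deformations of $M$ admit solitons. Criteria for the existence of
solitons on all small equivariant deformations were given by Tian-Zhang-Zhu
\cite{tzz} and Futaki \cite{fut2}. Closed Weil-Petersson type forms on the bases
of smooth families were studied by Dervan and Hallam \cite{dh} by means of
equivariant fiber integrals.

In this paper we remove both hypotheses of \cite{csz} and make the conclusion
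global. We prove that the metric is K\"ahler on all of $\M$, in the sense that it
has continuous strictly plurisubharmonic local potentials. Moreover, $\M$ is
Zariski open in a normal projective variety $\bar\M$ whose boundary points
represent singular solitons, and the metric extends as the curvature of a
continuous metric on an ample $\R$-line bundle over $\bar\M$; see
Theorem~\ref{main}. In particular, $\M$ is quasi-projective and has finite volume.

The main new ingredient is Proposition~\ref{lip}. It says that the Weil-Petersson
norm of a deformation bounds the speed of the corresponding Hilbert point, modulo
linear transformations, with a constant that is uniform on $\M$. This gives
positivity along the boundary without any deformation theory of singular
solitons. We do not know an earlier proof of this bound even for
K\"ahler-Einstein manifolds, where it gives an analytic proof that the normalized
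compactification is projective.

Section~\ref{hilb} recalls the compactness and uniqueness theorems for solitons
and sets up the parameter space. In Section~\ref{wp} we recall the results of
\cite{csz} and state the main theorem. We then construct the line bundle, treat
the Kuranishi space, compactify $\M$, and prove the lower bound.

\section{The Hilbert Scheme of K\"ahler-Ricci Solitons}\label{hilb}

Let $(M^n,\omega)$ be a Fano K\"ahler-Ricci soliton. Thus
$\operatorname{Ric}(\omega)=\omega+\ddb f$, and $X=\nabla^{1,0}f$ is holomorphic.
We write $\omega^{[j]}=\omega^j/j!$ and $\Omega=e^f\omega^{[n]}$, and normalize
$f$ by
\[
\int_M\Omega=\int_M\omega^{[n]}=:V.
\]
The operator $\Delta_f=\Delta+\bar X$ is self-adjoint on $L^2(\Omega)$, and
$\nabla^{1,0}$ maps $\ker(1+\Delta_f)$ isomorphically onto the space of
holomorphic vector fields \cite{fut1}. The volume form $\Omega$ is also a
Hermitian metric on $K_M^{-1}$ with curvature $\omega$. We give
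$H^0(M,K_M^{-k})$ the norm $\|s\|^2=\int_M|s|^2\Omega$.

The following extension of the work of Donaldson-Sun \cite{ds} is due to
Phong-Song-Sturm \cite[Theorems 1.1, 1.2 and \S\S2, 4, 6]{pss}. Their assumption
on the Futaki invariant was removed in \cite{gpss}.

\begin{theorem}\label{cpt}
There are constants $k$ and $C$, depending only on $n$, with the following
properties.
\begin{enumerate}
\item For every soliton, $K_M^{-k}$ is very ample, and an orthonormal basis
$s_0,\dots,s_m$ of its sections satisfies
\[
|f|\le C,\qquad C^{-1}\le\sum|s_\alpha|^2\le C,\qquad
\sum|\nabla s_\alpha|^2\le C.
\]
\item Every sequence of solitons embedded by such bases has a subsequence which
converges in the Hilbert scheme to a $\Q$-Fano variety, that is, a normal Fano
variety with log terminal singularities. On compact subsets of its regular part,
the metrics, Ricci potentials and sections converge smoothly. The limit is a
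soliton with bounded local potentials, embedded by an orthonormal basis.
\end{enumerate}
\end{theorem}

Let $\Aut(M,X)$ be the group of automorphisms preserving $X$. The next theorem is
due to Tian-Zhu \cite{tz} and Berman-Witt Nystr\"om \cite{bw}; see also
\cite{hl}.

\begin{theorem}\label{uniq}
Let $M$ be a $\Q$-Fano variety with a soliton $(\omega,X)$.
\begin{enumerate}
\item The soliton is unique modulo $\Aut_0(M)$, and modulo $\Aut_0(M,X)$ if $X$
is fixed.
\item $\Aut_0(M,X)$ is the complexification of its compact subgroup of
isometries, and the modified Futaki invariant vanishes on its Lie algebra.
\item If a $\C^*$-equivariant degeneration of $(M,X)$ has a $\Q$-Fano central
fiber $(M',X')$ and zero modified Futaki invariant, then $(M',X')\cong(M,X)$.
\end{enumerate}
\end{theorem}

The Lie derivative $L_X$ is Hermitian on $H^0(M,K_M^{-k})$. So we may assume that
$L_Xs_\alpha=\xi_\alpha s_\alpha$ with $\xi_0\le\dots\le\xi_m$, and then $X$ is
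induced by the matrix $\xi=\operatorname{diag}(\xi_\alpha)$.

By \cite{kmm}, only finitely many Hilbert polynomials occur. The same is true of
$\xi$. Indeed, choose a basis diagonalizing a maximal torus of $\Aut(M)$ which
contains the flow of $X$. This torus is the identity component of the stabilizer
of $M$ in the diagonal torus of $PGL(m+1)$, and there are finitely many such
stabilizers on a Hilbert scheme. The embedded Fano manifolds fixed by one of them
form finitely many connected families. Along each family the weights on the
anticanonical ring are constant, and these weights determine $X$ by \cite{tz}.

Fix $\xi$. Let $T$ be the closure of $\exp(\ii\,\R\xi)$, let
$G=\prod_aGL(m_a,\C)$ be the centralizer of $\xi$ in $GL(m+1,\C)$, with Lie
algebra $\g$, and let $K=G\cap U(m+1)$. The Fano manifolds embedded by a basis of
$H^0(K_M^{-k})$ with $L_Xs_\alpha=\xi_\alpha s_\alpha$ form an open subset of the
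$T$-fixed locus of the Hilbert scheme. Let $H$ be a connected component of this
subset. The Euler and normal sequences and Kodaira-Nakano vanishing show that $H$
is smooth and that the Kodaira-Spencer map induces
\begin{equation}\label{ks}
T_yH/\g\cdot y\cong H^1(M_y,T^{1,0}M_y)^T .
\end{equation}

Let $Y\supset H$ be the normalization of the closure of $H$, and let
$\pi:\XX\to Y$ be the universal family, with fibers $M_y$. Fix a large $r$. The
spaces $I(y)$ of forms of degree $r$ vanishing on $M_y$ define a finite
$G$-equivariant map $\nu:Y\to\Gr$ to a Grassmannian, which is an embedding on $H$.

Consider the open set of $y$ for which $M_y$ is normal and lies in no hyperplane.
Over this set, on the locus where $\pi$ is smooth, we have
\[
\mathcal O(1)\otimes K_{\XX/Y}^{k}=\pi^*\N
\]
for a $G$-linearized line bundle $\N$. In fact, the left side is trivial on the
generic fiber and all fibers are integral. So it is the pull-back of a Weil
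divisor, which is Cartier by flat descent. It follows by inversion of adjunction
that the subset $Y^\circ$ over which $M_y$ is also $\Q$-Fano is open. If
$y\in Y^\circ$ and $0\ne e\in\N_y$, the homogeneous coordinates give a basis
$s_\alpha=x_\alpha/e$ of $H^0(K_{M_y}^{-k})$, by Kawamata-Viehweg vanishing. We
still have $L_Xs_\alpha=\xi_\alpha s_\alpha$, since $T$ acts trivially on $\N$
over $H$ and hence everywhere.

Let $Z^\circ\subset H$ be the set of points at which this basis is orthonormal,
for some $e$ and some soliton with vector field $X$. Let $Z$ be its closure in
$Y$. By Theorem~\ref{cpt}, $Z\subset Y^\circ$, $Z\cap H=Z^\circ$, and every
$z\in Z$ has such an $e$ and such a soliton.

\begin{corollary}\label{orb}
For $z\in Z$ we have $Gz\cap Z=Kz$, and $G_z$ is the complexification of $K_z$.
The soliton on $M_z$ just described is unique.
\end{corollary}

\begin{proof}
Since $\nu$ is finite, $G_z^0/\C^*=\Aut_0(M_z,X)$. Suppose $gz\in Z$. By
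Theorem~\ref{uniq}(1), there is $h\in G_z^0$ such that $gh$ is an isometry
between the chosen solitons. Then $gh\in\C^*K$. This gives $gz\in Kz$ and
$G_z=K_zG_z^0$. By Theorem~\ref{uniq}(2), the elements of $K\cap G_z^0$ which
preserve a chosen soliton already form a maximal compact subgroup of $G_z^0$,
with complexification $G_z^0$. So $G_z=K_z^{\C}$, and all of $K\cap G_z^0$
preserves that soliton. Taking $g=1$ above now gives uniqueness.
\end{proof}

We define
\[
\M=Z^\circ/K\ \subset\ \bar\M=Z/K,
\]
where the disjoint union over the finitely many choices of $\xi$ and $H$ is
understood. The space $\bar\M$ is compact and Hausdorff. The points of $\M$ are
the isomorphism classes of $n$-dimensional Fano manifolds admitting a soliton. In
the proofs we work with one $H$ at a time.

\section{The Weil-Petersson Metric}\label{wp}

We begin with the definition and the results of \cite{csz} and with our main
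theorem. Its proof occupies the remaining subsections.

\subsection{The Weil-Petersson metric on families of solitons}

Suppose the fibers of a holomorphic family carry solitons depending smoothly on
the parameter. Let $A$ be the $f$-harmonic representative of the Kodaira-Spencer
class of a tangent vector $\pa_t$. That is, $\bar\pa A=0$ and
$\bar\pa_f^*A=0$, where the adjoint is taken with respect to $\Omega$. Following
\cite{csz}, set
\begin{equation}\label{def}
\|\pa_t\|_{WP}^2=\int_M\tr(A\bar A)\,\Omega=\int_M|A|^2\,\Omega .
\end{equation}

\begin{theorem}[Cao-Sun-Zhang \cite{csz}]\label{old}
The form \eqref{def} on $H^1(M,T^{1,0}M)$ is independent of the soliton exactly
when $\Aut_0(M)$ acts trivially on the Kuranishi space. If the form is
independent of the solitons and all small deformations of $M$ admit solitons,
then it is a K\"ahler metric on the Kuranishi space.
\end{theorem}

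By a \emph{soliton family} we mean a family as above, over a complex manifold,
whose soliton vector fields form a holomorphic vector field on the total space.
Such a family is locally induced by a holomorphic map to some $H$: use a
holomorphic frame of eigensections of $L_X$. An \emph{$\R$-line bundle} is a
formal real combination of line bundles. Its frames and metrics are the
corresponding formal products.

\begin{theorem}\label{main}
In every dimension $n$, the space $\bar\M$ is a compact normal complex space which
contains the moduli space $\M$ as a dense Zariski open subset. It carries an
$\R$-line bundle $L$ with a continuous metric whose curvature current
$\omega_{WP}$ has the following properties.
\begin{enumerate}
\item The classifying map of any soliton family is holomorphic, and it pulls
$\omega_{WP}$ back to the Weil-Petersson form \eqref{def}.
\item On $\M$, the local potentials of $\omega_{WP}$ are strictly
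plurisubharmonic.
\item Near every point of $\bar\M$ we have $\omega_{WP}\ge\ddb|F|^2$ for some
holomorphic map $F$ to a vector space with an isolated zero at that point.
\item $L$ is ample. Hence $\bar\M$ is projective and $\M$ is quasi-projective. A
$d$-dimensional component of $\M$ has the finite volume $(2\pi)^dL^d/d!$, the
intersection number being taken on its closure.
\end{enumerate}
\end{theorem}

\begin{remark}
The hypotheses of Theorem~\ref{old} fail, for example, on the product of the
Mukai-Umemura threefold with the one-point blow-up of $\PP^2$. This manifold
carries a soliton which is not Einstein, and $PSL(2,\C)$ acts nontrivially on its
Kuranishi space. Theorem~\ref{main} includes such points.
\end{remark}

\begin{remark}
The space $\bar\M$ maps onto the set of isomorphism classes of limits in
Theorem~\ref{cpt}, with finite fibers. Since we have normalized, we do not claim
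that this map is injective on the boundary.
\end{remark}

\subsection{The weighted CM bundle}

On $\PP^m$ put
\[
\omega_{FS}=\frac1k\ddb\log|x|^2,\qquad
\theta=\frac{\sum\xi_\alpha|x_\alpha|^2}{k|x|^2}+\text{const},\qquad
u_g=\frac1k\log\frac{|gx|^2}{|x|^2}\quad(g\in G).
\]
For a $T$-invariant potential $u$ on $M_y$, let $\omega_u=\omega_{FS}+\ddb u$ and
$\theta_u=\theta+X(u)$, so that $X\lrcorner\,\omega_u=\ii\,\bar\pa\theta_u$. Set
\[
\MA(u)=e^{\theta_u}\omega_u^{[n]},\qquad
E_y(u)=\int_0^1\!\!\int_{M_y}u\,\MA(tu)\,dt .
\]
For $y\in H$, the differential of $E_y$ at $u$ is $\MA(u)$ \cite{tz,bw}. The mass
of $\MA(u)$ is independent of $u$ and $y$, and we choose the constant in $\theta$
so that it equals $V$.

If $u$ is smooth and $T$-invariant on the total space of a family pulled back from
$H$, let $\gamma(u)=\pi_*(e^{\theta_u}\omega_u^{[n+1]})$. Contractions with $X$ or
$\bar X$ have zero fiber integral. Hence, for $T$-invariant $\psi$,
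\[
\ddb\,\pi_*\big(\psi e^{\theta_u}\omega_u^{[n]}\big)
=\pi_*\Big(e^{\theta_u}\big(\ddb\psi\wedge\omega_u^{[n]}
+X(\psi)\,\omega_u^{[n+1]}\big)\Big).
\]
The right side is the derivative of $\gamma$ in the direction $\psi$. Therefore
\begin{equation}\label{var}
\gamma(u)-\gamma(0)=\ddb E(u).
\end{equation}

\begin{proposition}\label{chow}
There is a $G$-linearized $\R$-line bundle $\Lambda$ on $Y$ with a continuous
metric whose curvature on $H$ is $\gamma(0)$, and such that
\begin{equation}\label{kn}
\log\|g\ell\|^2=\log\|\ell\|^2-E_y(u_g)
\end{equation}
for all $g\in G$, $y\in Y^\circ$ and frames $\ell$ of $\Lambda_y$.
\end{proposition}

\begin{proof}
Let $p:\widetilde Y\to Y$ be a projective resolution which is an isomorphism over
$H$, and let $\mu$ be the moment map of $T$ on $(\PP^m,\omega_{FS})$. For a smooth
function $\chi$, the family over $\widetilde Y$ defines a current
$\gamma_\chi=\pi_*(\chi(\mu)\omega_{FS}^{[n+1]})$. It is closed, because the
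differential of the integrand is a sum of contractions with vertical vector
fields. It is positive if $\chi\ge0$.

We claim that $[\gamma_\chi]$ lies in the real span of the classes of line bundles
pulled back from $Y$. We use the fiber bundle construction for polynomial weights,
as in \cite{hl,ajl}. For a circle subgroup $\lambda$ of $T$, the space
$(\XX\times S^{2j+1})/\lambda$ is a flat projective family over $Y$ of relative
dimension $n+j$. On it $\mathcal O(1)$ induces a Hermitian line bundle. In the
splitting given by the Hopf connection, its curvature is
$k(\omega_{FS}\pm\mu_\lambda\omega_{\PP^j})$. The fiber integral of the
$(n+j+1)$-st power of this form is a nonzero multiple of
$\gamma_{\mu_\lambda^j}$. Up to a constant it represents the class of the Deligne
pairing \cite{del}, which is a line bundle on $Y$. The powers $\mu_\lambda^j$ span
the polynomials, and $[\gamma_\chi]$ is continuous in $\chi$ for uniform
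convergence on $\mu(\PP^m)$. Since subspaces of $H^2(\widetilde Y,\R)$ are closed,
the claim follows.

Take $\chi(\mu)=e^\theta$. Then $\gamma_\chi=p^*\Theta+\ddb h$, where $\Theta$ is
the curvature of a smooth metric on an $\R$-line bundle $\Lambda$ over $Y$. The
current $\gamma_1$ has continuous local potentials \cite{mor}. For large $C$, both
$\gamma_\chi$ and $C\gamma_1-\gamma_\chi$ are positive. So $h$ is both upper and
lower semicontinuous. By the maximum principle it is constant on the fibers of
$p$, which are connected. Thus $h$ descends to $Y$ and gives a continuous metric
with curvature $\gamma(0)$ on $H$. Since $Y$ is normal and $G$ is connected,
$\Lambda$ can be linearized. By averaging we make the metric $K$-invariant.

By \eqref{var}, the function
\[
b(g,y)=\log\|\ell\|^2-\log\|g\ell\|^2-E_y(u_g)
\]
is pluriharmonic on $G\times H$. It is left $K$-invariant and vanishes at $g=1$.
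Hence $\pa_gb$ is a closed left invariant holomorphic form on $G$, and
$b=\sum_ac_a(y)\log|\det g_a|^2$. The $c_a$ are real and holomorphic, so they are
constant. Twisting the linearization by a real character gives $b=0$. Both sides
of \eqref{kn} are continuous in $y$, so it holds on $Y^\circ$.
\end{proof}

Define $\LL=\frac Vk\N-\Lambda$ on $Y^\circ$. A CM $\R$-line bundle for Fano cones
appears in \cite{od2}. For $0\ne e\in\N_y$, let
$\Omega_e=(\sum|x_\alpha/e|^2)^{-1/k}$. This is a volume form of finite mass on
$M_y$, with Ricci form $\omega_{FS}$. For a frame
$\sigma=\ell^{-1}\otimes e^{V/k}$ of $\LL_y$, consider the modified Ding
functional
\[
\D(\sigma,u)=\log\|\ell\|^2-E_y(u)-V\log\int_{M_y}e^{-u}\Omega_e .
\]
It is unchanged when a constant is added to $u$, and
$\D(a\sigma,u)=\D(\sigma,u)-\log|a|^2$. So each $u$ defines a norm on $\LL_y$. For
$y\in H$, the critical points in $u$ are the solitons with vector field $X$. From
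\eqref{kn}, $g^*\Omega_{ge}=e^{-u_g}\Omega_e$ and the cocycle property of $E$, we
obtain
\begin{equation}\label{inv}
\D(g\sigma,u)=\D(\sigma,u\circ g+u_g)
\end{equation}
for $y\in H$, and also for $y\in Y^\circ$ when $u=0$.

\begin{corollary}\label{wt}
If a one-parameter subgroup of $G$ fixes $y\in Y^\circ$, its weight on $\LL_y$ is
a fixed nonzero multiple of its modified Futaki invariant. Moreover,
$\LL=\sum a_i\LL_i$, where $a_i\in\R$ and the $\LL_i$ are linearized line bundles
such that $G_z^0$ acts trivially on $(\LL_i)_z$ for every $z\in Z$.
\end{corollary}

\begin{proof}
After conjugating in $G$, we may assume that the subgroup has a Hermitian
generator $\eta$. Let $\dot u$ be the derivative of $u_{\exp t\eta}$ at $t=0$, and
let $a$ be its mean with respect to $\Omega_e$. By \eqref{inv},
\[
\frac d{dt}\Big|_{t=0}\D(e^{t\eta}\sigma,0)
=-\int_{M_y}(\dot u-a)\,e^\theta\omega_{FS}^{[n]} .
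\]
Up to a fixed factor, $\dot u-a$ is the Hamiltonian for the canonical lift of
$\eta$ to $K_{M_y}^{-1}$. So the integral is the modified Futaki invariant of
\cite{tz,bw}, up to a fixed factor.

Write $\LL=\sum a_i\LL_i$ with the $a_i$ linearly independent over $\Q$. By
Theorem~\ref{uniq}(2), a one-parameter subgroup of $G_z$ has weight zero on
$\LL_z$. Its weights on the $(\LL_i)_z$ are integers, so they all vanish. As
$G_z^0$ is reductive, it acts trivially.
\end{proof}

Next we relate $\D$ to \eqref{def}. The computation uses the horizontal lift of
Schumacher \cite{sch}, and is a weighted form of the formulas in \cite{ber,don}.

\begin{proposition}\label{levi}
Let $y(t)$ be a holomorphic disc in $H$, and let $\sigma$ and $e$ be holomorphic
frames along it. Let $u$ be a smooth $T$-invariant family of K\"ahler potentials,
and put $\Omega=e^{-u}\Omega_e$. Suppose that $u$ is a soliton potential at $t=0$,
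and that $\pa_t|_{t=0}\log(\MA(u)/\Omega)$ has holomorphic gradient. Then the
horizontal lift $v$ of $\pa_t$ with respect to $\omega_u$ gives an $f$-harmonic
form $A=\bar\pa v$ on $M_{y(0)}$, and
\[
\pa_t\pa_{\bar t}\big|_{t=0}\D(\sigma,u)=\|\pa_t\|^2_{WP}.
\]
In particular, this holds at every point of a soliton family.
\end{proposition}

\begin{proof}
The function $\log(\MA(u)/\Omega)$ is constant on the central fiber, so its
$t$-derivative there does not depend on a lift. We may assume that this constant
is zero. In local coordinates let $e^{-\phi}$ be the density of $\Omega$. Then
$\omega_u=\ddb\phi$ on the total space, and
\[
v=\pa_t+a^i\pa_i,\qquad a^i=-g^{i\bar j}\phi_{t\bar j},\qquad
A^i_{\bar j}=\pa_{\bar j}a^i .
\]
With $c=\phi_{t\bar t}-|a|^2$ we have $v\lrcorner\,\omega_u=\ii\,c\,d\bar t$. So
$L_v\omega_u$ vanishes on the fibers and $v(\theta_u)=0$. Thus $L_v\MA(u)=0$ on
the fibers, while $L_v\Omega=-\beta\,\Omega$ with
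\[
\beta=\phi_t+a^i\phi_i-\pa_ia^i=v\big(\log(\MA(u)/\Omega)\big).
\]
Differentiating, and writing $W^i=\bar v(a^i)$ for the $(1,0)$ part of
$[\bar v,v]$, we find
\begin{equation}\label{beta}
\beta_{\bar j}=-(\pa_i-\phi_i)A^i_{\bar j},\qquad
\bar v(\beta)=c+\tr(A\bar A)-(\pa_i-\phi_i)W^i .
\end{equation}
The tensor $g_{i\bar l}A^i_{\bar j}=-\nabla_{\bar j}\nabla_{\bar l}\phi_t$ is
symmetric. So at $t=0$ the first equation reads
$\bar\pa_f^*A=\nabla^{1,0}\beta$. A holomorphic vector field in the image of
$\bar\pa_f^*$ is zero. Hence $A$ is $f$-harmonic and $\beta$ is constant on the
central fiber.

Let $J(t)=\int\Omega$. Then $J_t=-\int\beta\,\Omega$ and
$J_{t\bar t}=\int(|\beta|^2-\bar v(\beta))\Omega$. Since $\beta$ is constant at
$t=0$, \eqref{beta} gives
\[
-V\pa_t\pa_{\bar t}\big|_{t=0}\log J=\int(c+|A|^2)\,\Omega .
\]
By Proposition~\ref{chow} and \eqref{var}, the remaining terms of $\D$ contribute
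$-\gamma(u)$, whose coefficient at $t=0$ is $-\int c\,\Omega$.
\end{proof}

\subsection{The Weil-Petersson metric on the Kuranishi space}

We recall three facts about the quotient $q:S\to Q=S/\!/R$ of an affine variety by
a reductive group.
\begin{enumerate}
\item[(Q1)] Each fiber contains exactly one closed orbit. Every point of the fiber
degenerates into that orbit along a one-parameter subgroup \cite{kem}.
\item[(Q2)] If $Ry$ is closed, then $q$ maps each neighborhood of $y$ onto a
neighborhood of $q(y)$, in the classical topology \cite{nee}.
\item[(Q3)] At a fixed point, a holomorphic germ invariant under a maximal compact
subgroup is the pull-back of a holomorphic germ on $Q$ \cite{lun2}.
\end{enumerate}

Fix $z\in Z$ and put $R=G_z$. We choose a Luna slice \cite{lun1} as follows. The
group $G_{\nu(z)}$ contains $R$ with finite index, so it is reductive. In the
Pl\"ucker space of $\Gr$, take a $G_{\nu(z)}$-invariant affine chart centered at
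$\nu(z)$, and an invariant linear complement $S_1$ to the tangent space of the
orbit. Let $S$ be an irreducible $R$-invariant affine neighborhood of $z$ in
$\nu^{-1}(S_1)$. We shrink $S$ by removing zero sets of invariant functions, so
that:
\begin{itemize}
\item $G\times_RS\to Y$ is \'etale, and hence $S$ and $Q=S/\!/R$ are normal;
\item $S\subset Y^\circ$, and $S\subset H$ if $z\in Z^\circ$;
\item a multiple of each $\LL_i$ has an $R$-invariant frame on $S$.
\end{itemize}
The last condition can be met by Corollary~\ref{wt} and the Reynolds operator. It
gives an invariant frame $\sigma$ of $\LL$.

The \'etale map identifies a $K$-invariant neighborhood $O$ of $Kz$ in $Y$ with an
open subset of $G\times_RS$. We extend $q$ and $\sigma$ to $O$ by $q[g,y]=q(y)$
and $\sigma[g,y]=g\sigma(y)$. By (Q3) and Corollary~\ref{orb}, every $K$-invariant
holomorphic function near $Kz$ factors holomorphically through $q$.

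In the same way, homogeneous generators of $\C[S_1]^{G_{\nu(z)}}$ extend to a
$K$-invariant holomorphic map $F$ on a neighborhood of $K\nu(z)$ in $\Gr$. We also
write $F$ for the induced map on $Q$. Since $\nu$ is finite, so is
$\nu^{-1}(S_1)/\!/R\to S_1/\!/G_{\nu(z)}$. Hence $F$ has an isolated zero at
$q(z)$. If $z\in Z^\circ$, then $F$ is an embedding near $q(z)$, because $\nu$ is
an embedding on $H$.

For $z\in Z^\circ$, \eqref{ks} shows that the germ of $S$ is the $T$-equivariant
Kuranishi space of $M_z$. The reduction to finite dimensions below follows the
method of Sz\'ekelyhidi \cite{sze}, and part (3) is a form of Inoue's local
existence theorem \cite{ino}.

\begin{theorem}\label{loc}
Let $z\in Z^\circ$. For $y\in S$ near $z$ there is a smooth family of
$T$-invariant K\"ahler potentials $u(y)$ such that $\Psi(y)=\D(\sigma(y),u(y))$ is
$K_z$-invariant and the following hold.
\begin{enumerate}
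\item $\ddb\Psi$ is a K\"ahler form on $S$ near $z$, equal to \eqref{def} at $z$.
\item On the manifold $S^{R^0}$ of points fixed by $R^0$, the $u(y)$ are soliton
potentials, and \eqref{def} is K\"ahler with potential $\Psi$.
\item $q$ maps each neighborhood of $z$ in $Z^\circ$ onto a neighborhood of
$q(z)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose holomorphic coordinates on $S$, centered at $z$, in which $K_z$ acts
unitarily. Trivialize the family smoothly and $K_z$-equivariantly over a ball. Let
$u_z$ and $\Omega$ be the soliton potential and the weighted volume form on $M_z$,
and set
\[
\mathcal P(y,u)=\frac1\Omega\left(\MA(u)
-\frac{Ve^{-u}\Omega_e}{\int_{M_y}e^{-u}\Omega_e}\right).
\]
The derivative of $\D$ in a direction $\psi$ is $-\int\psi\,\mathcal P\,\Omega$.
On real $T$-invariant functions, the linearization of $\mathcal P$ at $(z,u_z)$ is
the self-adjoint operator
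\[
\psi\mapsto(1+\Delta_f)\psi-\frac1V\int\psi\,\Omega .
\]
Its kernel $\hh$ consists of the Hamiltonians of the holomorphic Killing fields
commuting with $X$, constants included. The implicit function theorem in H\"older
spaces gives a unique $u(y)\in u_z+\hh^\perp$ near $u_z$ with
$\mathcal P(y):=\mathcal P(y,u(y))\in\hh$. This family is smooth and
$K_z$-equivariant.

Along a disc through $z$, the derivative of $\mathcal P$ lies in $\hh\otimes\C$.
Up to an additive constant it is the function appearing in Proposition~\ref{levi}.
That proposition and \eqref{ks} give (1).

For $\eta\in\ii\operatorname{Lie}(K_z)$, \eqref{inv} gives
\[
\frac d{dt}\Big|_{0}\Psi(e^{t\eta}y)=-\int h_\eta(y)\,\mathcal P(y)\,\Omega,
\quad
h_\eta(y)=\frac d{dt}\Big|_{0}\big(u(e^{t\eta}y)\circ e^{t\eta}+u_{\exp t\eta}\big).
\]
The functions $h_\eta(z)$ span $\hh$, the scalar matrices giving the constants. So
for $y$ near $z$ the projections of the $h_\eta(y)$ to $\hh$ still span $\hh$.
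Therefore $\mathcal P(y)=0$ whenever $y$ is a critical point of $\Psi$ along its
$R$-orbit. This applies to all points of $S^{R^0}$, and (2) follows from
Proposition~\ref{levi}.

The pluriharmonic part of the second order Taylor polynomial of $\Psi$ is
$\operatorname{Re}P$ for a $K_z$-invariant holomorphic polynomial $P$. On a small
closed ball $B$, (1) gives
\[
C^{-1}|y|^2\le\Psi-\operatorname{Re}P\le C|y|^2,
\]
and $P$ is constant on the fibers of $q$ by (Q3). Given $y_0$ near $z$, let $y$
minimize $\Psi$ on $B\cap q^{-1}(q(y_0))$. Then $|y|\le C|y_0|$. So $y$ is
interior to $B$ and is critical along its orbit, and $u(y)$ is a soliton
potential. The Gram matrix of the coordinates for this soliton commutes with $T$
and is close to a scalar. Hence $gy\in Z^\circ$ for some $g\in G$ close to $1$,
and $q(gy)=q(y_0)$. Since $gy\to z$ as $y_0\to z$, (Q2) gives (3).
\end{proof}

\begin{remark}
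Suppose $\Aut_0(M,X)$ acts trivially on $H^1(M,T^{1,0}M)$. Then $S=S^{R^0}$ near
$z$, and this is the full Kuranishi space. Thus (2) contains the K\"ahler
assertion of Theorem~\ref{old}. For the existence of the nearby solitons in this
case, compare \cite{tzz,fut2}.
\end{remark}

\subsection{The compactified moduli space}

We now show that the quotients $Q$ are charts for $\bar\M$. Slices were used in
this way for K\"ahler-Einstein manifolds in \cite{od,lwx1}.

\begin{theorem}\label{chart}
For each $z\in Z$, the map $q$ induces a homeomorphism from a neighborhood of
$[z]$ in $\bar\M$ onto a neighborhood of $q(z)$ in $Q$. These charts make $\bar\M$
a compact normal complex space, and $\bar\M\setminus\M$ is a nowhere dense
analytic subset.
\end{theorem}

\begin{proof}
Let $w=[g,y]\in Z\cap O$. We first show that $Ry$ is closed. By (Q1), a
one-parameter subgroup of $R$ degenerates $y$ to a point $y'\in S$ with closed
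orbit. It has weight zero on $\LL_{y'}$, because $\sigma$ is invariant. By
Corollary~\ref{wt} and Theorem~\ref{uniq}(3), $(M_{y'},X)\cong(M_y,X)$. So $G_y$
and $G_{y'}$ have the same dimension. The same holds for $R_y$ and $R_{y'}$, since
$G\times_RS\to Y$ is \'etale. Therefore $Ry=Ry'$.

It follows that two points of $Z\cap O$ with the same image in $Q$ lie in one
$G$-orbit. By Corollary~\ref{orb} they lie in one $K$-orbit. Thus $q$ is injective
on $(Z\cap O)/K$.

Let $O'\Subset O$ be a $K$-invariant open neighborhood of $Kz$. The compact set
$q(Z\cap\pa O')$ misses $q(z)$. Let $Q'$ be a connected open neighborhood of
$q(z)$ disjoint from it. Then
\begin{equation}\label{prop}
q:\big(Z\cap O'\cap q^{-1}(Q')\big)/K\longrightarrow Q'
\end{equation}
is proper and injective. We must show that it is onto.

The set $Q^\circ=Q\setminus q(S\setminus H)$ is Zariski open. Since the orbits
$Ry$ above are closed, a point $w\in Z\cap O$ lies in $Z^\circ$ exactly when
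$q(w)\in Q^\circ$. As $Z^\circ$ is dense in $Z$, the image of \eqref{prop} meets
$Q^\circ$. As $Q$ is normal and irreducible, $Q'\cap Q^\circ$ is connected and
dense in $Q'$. The image is closed, so it suffices to show that it is a
neighborhood of $q(w)$ for each $w\in Z^\circ$ in the domain.

Let $q_w$ be the quotient map of a slice at $w$. Near $Kw$ we have $q=h\circ q_w$
with $h$ holomorphic. Let $\mathcal W$ be a small neighborhood of $w$ in
$Z^\circ$. By Theorem~\ref{loc}(3), $q_w(\mathcal W)\supset q_w(O'')$ for some
neighborhood $O''$ of $w$ in $Y$. Hence $q(\mathcal W)\supset q(O'')$, and this is
a neighborhood of $q(w)$ by (Q2). So \eqref{prop} is a homeomorphism.

The factorization $q=h\circ q_w$ holds at every $w\in Z$ in the domain of the
chart. Now $h$ is a holomorphic local homeomorphism of normal spaces, so it is
locally biholomorphic. The charts are therefore compatible. In each of them, $\M$
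corresponds to $Q'\cap Q^\circ$.
\end{proof}

At points of $\M$, these charts are the quotients of the equivariant Kuranishi
spaces by $\Aut(M,X)$. They are the charts used in \cite{ino}, so the complex
structure on $\M$ is Inoue's.

\subsection{Positivity up to the boundary}

Fix a Hermitian metric on $\Gr$. The constant in the next estimate does not
deteriorate as the soliton degenerates.

\begin{proposition}\label{lip}
There is a constant $C$ with the following property. Let $y(t)$ be a holomorphic
disc in $H$ carrying a soliton family, such that the embedding at $t=0$ is
orthonormal. Then, for some $\eta\in\g$,
\[
\left|\frac d{dt}\Big|_{t=0}e^{-t\eta}\nu(y(t))\right|\le C\,\|\pa_t\|_{WP}.
\]
\end{proposition}

\begin{proof}
Let $s_\alpha(t)$ be the holomorphic sections giving the embeddings, orthonormal
at $t=0$. We use the notation of Proposition~\ref{levi}, and write
$\|A\|=\|\pa_t\|_{WP}$. On the central fiber put
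\[
\tau_\alpha=\nabla_vs_\alpha=v(s_\alpha)-k\,v(\phi)s_\alpha .
\]
Since $\phi_{t\bar j}+a^i\phi_{i\bar j}=0$, we have
\begin{equation}\label{dbar}
\pa_{\bar j}\tau_\alpha=A^i_{\bar j}\nabla_is_\alpha .
\end{equation}
Let $\sum_\beta\eta_{\alpha\beta}s_\beta$ be the orthogonal projection of
$\tau_\alpha$ to the holomorphic sections. The construction commutes with $T$, so
$\eta\in\g$. Replace $s(t)$ by $e^{-t\eta}s(t)$ and $y(t)$ by $e^{-t\eta}y(t)$.
Then every $\tau_\alpha$ is orthogonal to the holomorphic sections.

Regard $\tau_\alpha$ as an $n$-form with values in $K_M^{-k-1}$, a bundle with
curvature $(k+1)\omega$. H\"ormander's estimate, \eqref{dbar} and
Theorem~\ref{cpt}(1) give
\begin{equation}\label{hor}
\|\tau_\alpha\|^2\le\frac1{k+1}\int|A|^2|\nabla s_\alpha|^2\,\Omega\le C\|A\|^2 .
\end{equation}

Fix a Hermitian norm on the forms of degree $r$. Let $P\in I(y(0))$ have norm one,
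and extend it holomorphically to $P_t\in I(y(t))$. The velocity of $\nu(y(t))$ is
the homomorphism $P\mapsto\dot P\bmod I(y(0))$. Applying $\nabla_v$ to
$P_t(s(t))=0$ yields
\[
\dot P(s)=-\sum_\alpha\frac{\pa P}{\pa x_\alpha}(s)\,\tau_\alpha .
\]
By \eqref{hor} and the bound on $|s_\alpha|$, we get $\|\dot P(s)\|\le C\|A\|$.

It remains to show that
\[
\operatorname{dist}(P',I(z))\le C\|P'(s)\|_{L^2(M_z)}
\]
for all forms $P'$ of degree $r$, uniformly in $z\in Z^\circ$. Suppose not. Then
there are $z_j\to z\in Z$ and unit vectors $P_j\perp I(z_j)$ with
$\|P_j(s)\|\to0$. A subsequence converges to a unit vector $P_\infty\perp I(z)$.
By Theorem~\ref{cpt}(2), $P_\infty$ vanishes on the regular part of $M_z$. Since
$M_z$ is reduced, $P_\infty\in I(z)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The complex structure is given by Theorem~\ref{chart}. We divide the rest into
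four steps.

\smallskip
\noindent\emph{Step 1: the line bundle and its metric.}
Cover $\bar\M$ by finitely many charts. On the corresponding sets $O$, a common
multiple of each $\LL_i$ has $K$-invariant holomorphic frames. Their ratios are
holomorphic functions on the overlaps in $\bar\M$. So the $\LL_i$ descend to
$\Q$-line bundles $L_i$, and we put $L=\sum a_iL_i$.

For $w\in Z$, let $u_w=-\frac1k\log\sum|s_\alpha|^2$ be the potential of the
soliton of Corollary~\ref{orb}. The functions
\[
\Phi([w])=\D(\sigma(w),u_w)
\]
are the local weights of a metric on $L$. We claim that they are continuous. Since
$Z^\circ$ is dense, it suffices to consider sequences $w_j\to w$ with
$w_j\in Z^\circ$. We may pass to a subsequence as in Theorem~\ref{cpt}(2).

The vectors $e_j=x_\alpha/s_\alpha\in\N_{w_j}$ converge to a nonzero vector of
$\N_w$. With these frames, the last term of $\D$ equals $-V\log V$, both for $w_j$
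and for $w$. The first term is continuous by Proposition~\ref{chow}. In the
remaining term
\[
E_{w_j}(u_{w_j})=\int_0^1\!\!\int_{M_{w_j}}
u_{w_j}\,e^{(1-t)\theta+tf_j}\,\omega_{tu_{w_j}}^{[n]}\,dt,
\]
the functions are uniformly bounded, and the functions and forms converge locally
smoothly on the regular part of $M_w$. The measures $\omega_{tu_{w_j}}^{[n]}$ are
positive, of mass $V$. Their limit also has mass $V$ on the regular part, because
$u_w$ is bounded \cite{bt}. So no mass accumulates at the singular set, and
$E_{w_j}(u_{w_j})\to E_w(u_w)$. This proves the claim. We set
$\omega_{WP}=\ddb\Phi$.

\smallskip
\noindent\emph{Step 2: soliton families.}
Near a given point of its base, embed a soliton family by a holomorphic map $y(t)$
to $H$ such that the embedding at $t=0$ is orthonormal. Then $g(t)y(t)\in Z^\circ$
with $g(t)\in G$ close to $1$. In any chart containing $[y(0)]$, the classifying
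map is therefore $\kappa(t)=q(y(t))$, which is holomorphic. By \eqref{inv},
$\Phi(\kappa(t))=\D(\sigma(y(t)),u(t))$, where $u(t)$ are the soliton potentials.
Proposition~\ref{levi} now gives (1).

Let $F$ be the map attached to the chart. It is holomorphic and $K$-invariant on
an open subset of $\Gr$, so $dF$ annihilates the vector fields of $\g$. Shrink the
chart so that $dF$ is bounded. Proposition~\ref{lip} gives
$|\pa_t(F\circ\kappa)|\le C\|\pa_t\|_{WP}$, with $C$ depending only on the chart.
Rescale $F$ so that $C=1$. Then
\begin{equation}\label{low}
(\Phi-|F|^2)\circ\kappa\ \text{ is plurisubharmonic for every soliton family.}
\end{equation}

\smallskip
\noindent\emph{Step 3: the lower bound.}
Consider a chart $Q'\subset S/\!/R$, and let $d_0$ be the largest dimension of a
closed orbit in $S$. The points whose orbits have dimension less than $d_0$ form a
closed invariant subset of $S$. Its image, together with $Q\setminus Q^\circ$, is
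a proper subvariety $\Sigma\subset Q$.

Let $[w]\in Q'\setminus\Sigma$. Then $w\in Z^\circ$, and $\dim G_{w'}$ is constant
for $w'\in Z$ near $w$. Take a slice $S_w$ at $w$. By Theorem~\ref{chart}, all
closed orbits over points near $q_w(w)$ have stabilizers of dimension $\dim G_w$.
So they lie in the fixed manifold of $G_w^0$. Hence a neighborhood of $[w]$ is the
quotient of an open subset of this manifold by the finite group $G_w/G_w^0$. By
Theorem~\ref{loc}(2), this manifold carries a soliton family near $w$.

On a normal space, a continuous function which is plurisubharmonic outside a
nowhere dense analytic set is plurisubharmonic \cite{gr,fn}. By \eqref{low}, this
applies to $\Phi-|F|^2$, first across the branch locus of the finite quotient and
then across $\Sigma$. So $\Phi-|F|^2$ is plurisubharmonic on all of $Q'$, which is
(3). If the chart is centered at a point of $\M$, then $F$ is an embedding there,
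and we obtain (2).

\smallskip
\noindent\emph{Step 4: ampleness.}
Let $p\in\bar\M$, and use the chart centered at $p$. Since the zero of $F$ is
isolated, there are a relatively compact neighborhood $U$ of $p$ and $\delta>0$
with $|F|^2\ge3\delta$ on $\pa U$. Choose a smooth strictly plurisubharmonic
function $\psi$ with $\delta\le\psi\le2\delta$ on $\bar U$. The function
$b_p=\max(\psi-|F|^2,0)$ on $U$ extends by zero to a continuous function on
$\bar\M$. On $U$ we have
\[
\Phi+b_p=(\Phi-|F|^2)+\max(\psi,|F|^2).
\]
So the weights $\Phi+b_p$ are plurisubharmonic everywhere, and strictly so near
$p$.

Averaging finitely many $b_p$, we obtain a metric on $L$ with continuous strictly
plurisubharmonic weights. By Richberg's regularization on complex spaces
\cite[Theorem 1]{var}, $L$ has a smooth metric with strictly plurisubharmonic
weights. Since $\bar\M$ is compact, so does $\sum a_i'L_i$ for all rational $a_i'$
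close to $a_i$. These bundles are ample by Grauert's embedding theorem \cite{gra},
and $L$ is a convex combination of them. Thus $L$ is ample and $\bar\M$ is
projective. By Chow's theorem, $\M$ is quasi-projective.

Finally, pull $\omega_{WP}$ back to a resolution of a $d$-dimensional component.
Its potentials are bounded, so $\omega_{WP}^d$ has total mass $(2\pi)^dL^d$ and
charges no proper analytic subset \cite{bt}. This gives the volume formula and
completes the proof.
\end{proof}

\end{document}
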